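# Rounded Supersets for Chance Constrained Knapsack and Bin Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study knapsack and bin packing with independent on-off items, where a bin may overflow with probability at most $\delta$ and neither the capacity nor $\delta$ may be relaxed. By enclosing the overflow event in one of a short list of rounded events, we obtain deterministic polynomial-time algorithms with approximation ratio $(\log\log(1/\delta))^{O(1)}$. The ratios known since the work of Kleinberg, Rabani and Tardos in 1997 grow like powers of $\log(1/\delta)$. We also prove that no constant ratio is possible unless P = NP, and that our ratio is optimal up to its exponent unless NP has quasi-polynomial-time algorithms.

## 1. Introduction

We are given $n$ items. Item $i$ has a size $s_i>0$ and a value $v_i\ge0$, and it is *on* with probability $q_i>0$, independently of the others. Let $X_i$ indicate that it is on. A set $A$ of items is *feasible* if its violation event $V_A=\{\sum_{i\in A}s_iX_i>1\}$ has probability at most $\delta$. The knapsack and bin packing problems are

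$$\text{maximize }\sum_{i\in A}v_i\quad\text{subject to }\mathrm P(V_A)\le\delta,\tag{KP}$$

$$\text{minimize }b\quad\text{subject to }A_1\cup\dots\cup A_b=\{1,\dots,n\},\quad \mathrm P(V_{A_j})\le\delta\ \text{ for all }j.\tag{BP}$$

All data, including $\delta\in(0,1/2]$, are rational numbers written in binary. Every single item is assumed feasible.

Kleinberg, Rabani and Tardos (2000) began the study of approximation algorithms for these problems, motivated by bursty connections that share a link. The same model describes tasks that share a machine in a data center (Kanas and Rzadca 2023). Computing $\mathrm P(V_A)$ is #P-hard, and the known guarantees are of three types: a) those that enlarge the capacity; b) those that enlarge only the risk level; c) those that respect both.

Type a) includes the approximation schemes of Goel and Indyk (1999), Bhalgat, Goel and Khanna (2011), and Li and Yuan (2013). For type b), Kleinberg et al. obtain constant ratios when $\delta$ is replaced by $\delta^{1-\varepsilon}$, and De (2018) gives a knapsack approximation scheme with risk level $\delta+\varepsilon$.

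This paper concerns type c). To our knowledge, the best polynomial-time ratios for small $\delta$ are still those of Kleinberg et al. They are $O(\log\delta^{-1})$ for (KP) and $O(\sqrt{\log\delta^{-1}/\log\log\delta^{-1}})$ for (BP), the latter up to an additive term depending on $\delta$. It has remained open whether the dependence on $\delta$ is necessary.

Blanchet, Zhang and Zwart (2020) removed such a dependence for continuous programs with regularly varying risk factors. They enclose the violation events of a whole region of decisions in one simple event whose probability is still of order $\delta$. We pursue the same goal for packing, with a construction that loosely resembles theirs. On-off items have no scaling limit that singles out one enclosing event, so we use a list of events obtained by rounding the sizes to different grids. Most of the work goes into proving that this list is nearly complete.

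Our main contribution is to determine the dependence on $\delta$ up to a polynomial. Both problems can be approximated within $(\log\log\delta^{-1})^{O(1)}$ in polynomial time, with no relaxation and no additive term (Theorem 4). Neither admits a constant ratio unless P = NP, and some power of $\log\log\delta^{-1}$ is necessary unless NP has quasi-polynomial-time algorithms (Theorem 7).

Section 2 presents two examples, and Section 3 recalls the effective size method. Section 4 reduces both problems to finding a good list of linear tests. Section 5 constructs the list and states the guarantee. Section 6 gives the lower bounds. Proofs not given in the text are in Appendix A.

**Notation.** We write $\log$ for the logarithm to base 2, $\|y\|$ for the distance from $y$ to the nearest integer, and $a(S)=\sum_{i\in S}a_i$. Implied constants are absolute. Throughout,

$$D=\lceil\log(1/\delta)\rceil,\qquad \lambda=\max\{\lambda_0,\lceil\log 6D\rceil\},$$

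where $\lambda_0$ is a sufficiently large absolute integer constant. Thus $2^{-D}\le\delta<2^{1-D}$, the input length is at least of order $D$, and $\lambda\sim\log\log(1/\delta)$ as $\delta\to0$.

## 2. Running Examples

### 2.1. Items of Equal Size

Let $s_i=1/2$ and $q_i=q$ for all $i$. An overflow needs three items to be on, so $n$ items are feasible whenever $nq\le\delta^{1/3}$. If the size is increased by any positive amount, two items suffice, and for small $q$ the admissible order of $nq$ drops to $\delta^{1/2}$. A slight change of the sizes can therefore cost a power of $1/\delta$.

### 2.2. Avoiding a Subset Sum

Let $T$ and $\Delta$ be positive integers, and let $z_1,\dots,z_n\in[1,T)$ be rational. Assume that every sum of at most $T$ of these numbers either equals $T$ or differs from it by at least $1/\Delta$. Put

$$\Theta=\Delta(n+T+1),\qquad s_i=\frac{z_i}{T-1/(2\Delta)},\qquad q_i=2^{-\lfloor\Theta z_i\rfloor},\qquad\delta=2^{-\Theta T-1}.\tag{1}$$

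Proposition 5 shows that a set is feasible exactly when none of its subsets has $z$-sum $T$. Items of many different sizes can thus be compatible for arithmetic reasons, for instance when all $z_i$ are even and $T$ is odd.

## 3. Review of Effective Sizes

For every $\theta>0$, the Chernoff bound gives

$$\mathrm P(V_A)\le\exp\Big(-\theta+\sum_{i\in A}\ln(1-q_i+q_ie^{\theta s_i})\Big).$$

This yields a linear sufficient condition for feasibility, whose coefficients are known as effective sizes. It works well for very small items. However, it cannot distinguish a load above 1 from a load equal to 1, so in Section 2.1 it certifies only $nq=O(\delta^{1/2})$.

Kleinberg et al. (2000) and Kanas and Rzadca (2023) split the larger items into groups and treat the groups separately. This gives up compatibility between groups, of the kind seen in Section 2.2. We keep the linear form of the condition and let the algorithm choose among many such conditions.

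## 4. General Algorithmic Idea

A *test* is a function $w$ from the items to $[0,1]\cup\{\infty\}$. A set $A$ *passes* the test if $w(A)\le1$. We often use the following fact: if all items of $A$ have finite weight, next fit splits $A$ into at most $2w(A)+1$ passing sets.

**Property 1.** The list $\mathcal W$ of tests and the numbers $\rho,R$ satisfy the following.

a) Every set that passes a test in $\mathcal W$ is feasible.

b) For every feasible $A$ and all values $v\ge0$, some $B\subseteq A$ passes a test in $\mathcal W$ and has $v(B)\ge v(A)/\rho$.

c) Let each item $i$ order the tests by increasing $w(i)$, with ties broken by a fixed order. At most $R$ different orders arise.

**Lemma 1.** *Under Property 1, (KP) can be approximated within $2\rho$ and (BP) within $O(\rho\log 2R)$, deterministically and in time polynomial in the length of the input and of $\mathcal W$.*

**Remark 1.** We obtain a) by enclosing $V_A$ in a simpler event of probability at most $\delta$. Statement b) says that these supersets are not much too large. It plays the role of the bound $\mathrm P(L\in C_\delta)=O(\delta)$ in Blanchet et al. (2020). Our supersets have explicit probability bounds, so the algorithm needs no scenarios.

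### 4.1. Proof of Lemma 1

For (KP), run the greedy 2-approximation for the ordinary knapsack problem once for each test, and keep the best answer.

For (BP), let $b^*$ be the optimum. Solve the linear program

$$\min\ \sum_wy_w+\sum_{i,w}w(i)x_{iw}\quad\text{subject to}\quad\sum_wx_{iw}\ge1,\quad0\le x_{iw}\le y_w,\quad y\ge0,\tag{2}$$

in which $x_{iw}$ is present only when $w(i)<\infty$. By b) and linear programming duality, each bin of an optimal packing has a fractional cover by passing sets of total mass at most $\rho$. Add up these covers and label each set with a test that it passes. Let $y_w$ be the mass labelled $w$, and let $x_{iw}$ be the part of that mass on sets containing $i$. This shows that (2) has value at most $2\rho b^*$.

We round an optimal solution by the filtering method of Lin and Vitter (1992). Let $\Pi_i$ be the shortest initial segment of the order of item $i$ whose $y$-mass is at least $1/2$. Item $i$ puts $x$-mass more than $1/2$ on tests that are no cheaper than the last one in $\Pi_i$. Hence every $w\in\Pi_i$ satisfies $w(i)\le2\sum_{w'}w'(i)x_{iw'}$.

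There are at most $R$ distinct segments, and $2y$ hits each of them fractionally. The greedy algorithm therefore finds at most $2(1+\ln R)\sum_wy_w$ tests that hit them all (Lovász 1975). Assign each item to a chosen test in its segment, and apply next fit for each test. The number of bins is at most

$$2(1+\ln R)\sum_wy_w+4\sum_{i,w}w(i)x_{iw}=O(\rho\log 2R)\,b^*.\qquad\square$$

## 5. Constructing the Supersets and Summary of the Algorithm

### 5.1. Rounding Method

For a positive integer $M$, define

$$\psi_M(s)=\frac{\lceil Ms\rceil}{M+1}.$$

If $s(S)>1$, then $\sum_{i\in S}\lceil Ms_i\rceil$ is an integer greater than $M$, so $\sum_{i\in S}\psi_M(s_i)\ge1$. This is Chvátal–Gomory rounding. The functions $\psi_M$ are covering analogues of the dual feasible functions of Fekete and Schepers (2001).

If all sizes in $A$ are at most $1/K$, it follows that the violation event of every subset of $A$ is contained in

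$$C_{A,K,M}=\Big\{\sum_{i\in A}\psi_M(s_i)X_i\ge1,\ \ \sum_{i\in A}X_i>K\Big\}.$$

Our list $\mathcal W$ consists of the tests below. A weight is set to $\infty$ if it exceeds 1 or if the item lies outside the stated range.

- (T1) $w(i)=s_i$.
- (T2) $w(i)=q_i/\delta$.
- (T3) $w(i)=56\,q_is_i$, for $s_i\le4/D$.
- (T4) For each power of two $1\le K\le D$ and each integer $1\le M\le D$,
$$w_{K,M}(i)=\frac{6q_i}{K}\,2^{\lceil D\psi_M(s_i)\rceil},\qquad\text{for }\frac1{2K}<s_i\le\frac1K.$$

In Section 2.1, the test $w_{2,2}$ recovers the correct order $\delta^{1/3}$, because $\psi_2(1/2)=1/3$.

**Lemma 2.** *If $A$ passes $w_{K,M}$, then $\mathrm P(C_{A,K,M})\le\delta$. The list $\mathcal W$ satisfies statements a) and c) of Property 1 with $R=(2D)^{O(1)}$.*

> **Algorithm 1: Packing with rounded supersets**
>
> 1. Compute the weights of all items under (T1)–(T4).
> 2. For (KP), solve the ordinary knapsack problem of each test within a factor 2, and return the best set.
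> 3. For (BP), solve (2), select tests as in Section 4.1, and pack by next fit.

### 5.2. Approximation Guarantee

Statement b) of Property 1 rests on a deterministic covering theorem. To motivate it, write $q_i=2^{-D\phi_i}$. Roughly speaking, a feasible set cannot contain a subset $S$ with $\phi(S)\le1<s(S)$, since $S$ alone would overflow too often.

**Definition 1.** Let $K\le D/4$ be a positive integer. A *$K$-family* is a finite family of pairs $(\phi_i,s_i)$ with $\phi_i\ge0$ and $1/(2K)<s_i\le1/K$. It is *safe* if no subset $S$ satisfies $\phi(S)\le1<s(S)$. An integer $M$ *covers* item $i$ if $\psi_M(s_i)\le\phi_i+2/D$.

**Theorem 3.** *Let $U\ge K$. If no integer $M\in[1,D]$ covers more than $U$ items of a safe $K$-family, then the family has at most $\lambda^{75}U$ items.*

In words, a single rounding accounts for the safety of a $\lambda^{-75}$ fraction of any large safe family. To prove this, we use Fourier analysis to show that most sizes lie near a grid. Each such item is either covered or has a grid point in $[\phi_i,s_i)$. In the second case we pass to a coarser grid and repeat.

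Applying Theorem 3 to a random subfamily of a feasible set gives our main result.

**Theorem 4.** *The list $\mathcal W$ satisfies Property 1 with $\rho=O(\lambda^{78})$. Consequently, Algorithm 1 runs in deterministic polynomial time, returns only feasible sets, and has approximation ratio $O(\lambda^{78})$ for (KP) and $O(\lambda^{79})$ for (BP).*

**Remark 2.** We have not optimized the exponents. The improvement over earlier ratios is asymptotic in $\delta$.

## 6. Verifying Hardness in the Subset Sum Example

We first verify the description of feasibility given in Section 2.2.

**Proposition 5.** *In the instance (1), a set $A$ is feasible if and only if no $S\subseteq A$ has $z(S)=T$.*

Such instances can encode graphs of bounded degree, in a way that survives the deletion of most items.

**Proposition 6.** *Let $G$ be a graph with $\nu$ vertices and maximum degree $r\ge1$, and let $t\ge2$ be an integer. In time $(\nu t)^{O(rt^2)}$ one can construct an instance with $\log\log(1/\delta)=O(rt^2\log\nu t)$, whose items are partitioned into sets $Z_u$ of total value 1, one for each vertex $u$, such that:*

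1. *the union of the sets $Z_u$ over any independent set of $G$ is feasible;*
2. *if $u$ and $u'$ are adjacent, no feasible set has value at least $2/t$ in both $Z_u$ and $Z_{u'}$.*

**Theorem 7.** *The following hold for each of (KP) and (BP).*

1. *Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm has a constant approximation ratio.*
2. *There is a constant $c>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$, no polynomial-time algorithm has ratio $O(\lambda^c)$.*

**Remark 3.** The hard instances use very small values of $\delta$. Theorem 7 does not exclude running times polynomial in $1/\delta$. For (BP), it also does not exclude a constant ratio with an additive term depending on $\delta$.

## References

Alon N, Feige U, Wigderson A, Zuckerman D (1995) Derandomized graph products. *Computational Complexity* 5:60–75.

Alon N, Freiman G (1988) On sums of subsets of a set of integers. *Combinatorica* 8:297–306.

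Bhalgat A, Goel A, Khanna S (2011) Improved approximation results for stochastic knapsack problems. *SODA*.

Blanchet J, Zhang F, Zwart B (2020) Efficient scenario generation for heavy-tailed chance constrained optimization. arXiv:2002.02149.

De A (2018) Boolean function analysis meets stochastic optimization: An approximation scheme for stochastic knapsack. *SODA*. arXiv:1712.00918.

Erdős P, Sárközy A (1992) Arithmetic progressions in subset sums. *Discrete Mathematics* 102:249–264.

Feige U, Halldórsson M, Kortsarz G, Srinivasan A (2002) Approximating the domatic number. *SIAM Journal on Computing* 32:172–195.

Fekete S, Schepers J (2001) New classes of fast lower bounds for bin packing problems. *Mathematical Programming* 91:11–31.

Goel A, Indyk P (1999) Stochastic load balancing and related problems. *FOCS*.

Hoory S, Linial N, Wigderson A (2006) Expander graphs and their applications. *Bulletin of the AMS* 43:439–561.

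Kanas T, Rzadca K (2023) A Poisson-based approximation algorithm for stochastic bin packing of Bernoulli items. arXiv:2308.13512.

Kleinberg J, Rabani Y, Tardos É (2000) Allocating bandwidth for bursty connections. *SIAM Journal on Computing* 30:191–217. Preliminary version in *STOC* 1997.

Lev V (1997) Optimal representations by sumsets and subset sums. *Journal of Number Theory* 62:127–143.

Li J, Yuan W (2013) Stochastic combinatorial optimization via Poisson approximation. *STOC*. arXiv:1211.1149.

Lin JH, Vitter JS (1992) ε-approximations with minimum packing constraint violation. *STOC*.

Lovász L (1975) On the ratio of optimal integral and fractional covers. *Discrete Mathematics* 13:383–390.

Petrank E (1994) The hardness of approximation: Gap location. *Computational Complexity* 4:133–157.

## Appendix A. Proofs of Technical Results

### A.1. Proofs for Section 5

**Proof of Lemma 2.** Suppose $A$ passes $w=w_{K,M}$. On $C_{A,K,M}$, the set $S$ of items of $A$ that are on has $|S|>K$ and $\sum_{i\in S}\psi_M(s_i)\ge1$. Since $q_i\le2^{-D\psi_M(s_i)}Kw(i)/6$, a union bound over such sets gives

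$$\mathrm P(C_{A,K,M})\le2^{-D}\sum_{j>K}\frac{(K/6)^j}{j!}\le2^{-D}\sum_{j\ge2}(e/6)^j\le\delta.$$

A set passing (T1) never overflows, and a set passing (T2) is feasible by the union bound. For (T3), use $e^x-1\le14x$ on $[0,4]$ and the Chernoff bound with $\theta=D$. This gives $\mathrm P(V_A)\le e^{-D+14D/56}\le2^{-D}$.

For c), the point $4/D$ and the fractions in $(0,1]$ with denominator at most $2D$ cut the size axis into $O(D^2)$ points and open intervals. On each piece, every test is either identically infinite or, before truncation at 1, has a logarithm that is affine in $(\log s,\log q)$. The order of an item is thus determined by its piece and by the signs of $(2D)^{O(1)}$ affine functions on the plane. Since $k$ such functions have $O(k^2)$ sign patterns, c) follows. $\square$

The proof of Theorem 3 uses four lemmas. The first follows the Fourier approach to subset sums (see Alon and Freiman 1988), and builds progressions from disjoint sets in the spirit of Erdős and Sárközy (1992). Below, $m_0$ is a sufficiently large absolute constant, and $\lambda_0\ge2^{m_0}$.

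**Lemma 8.** *Let $m\ge m_0$, $K\ge m^5$, $n\ge Km^3$ and $1\le N\le2^m$ be integers. Let $x_1,\dots,x_n\in[1/(4K),1/K]$ be multiples of $1/N$. Let*

$$\Psi(y)=\sum_{\xi\in\mathbb Z,\ |\xi|\le H}g_\xi\cos(2\pi\xi y),\qquad H\le2^m,\quad g_0=1,\quad0\le g_\xi\le1.$$

*Suppose that $\Psi(x(S))\le0$ for every $S$ with $|x(S)-1|\le1/2$. Then some integer $\xi\in(K/4,H]$ satisfies $\|\xi x_i\|\le32m^3/K$ for all but at most $n/m$ indices $i$.*

*Proof.* A *switch* for $i$ is a pair of disjoint index sets $(S,S')$ with $|S|+|S'|\le2m$ and $x(S)-x(S')=x_i$. Call $i$ *robust* if, for every set $F$ of at most $K$ indices, it has a switch that avoids $F$.

We claim that fewer than $2m(2K+1)$ indices are not robust. For each such $i$, choose a set $F_i$ that witnesses this. Join two such indices $i,j$ if $j\in F_i$ or $i\in F_j$. This graph has average degree at most $2K$. If the claim fails, Turán's theorem gives an independent set of size $2m$. Its $2^{2m}$ subsets have at most $N+1$ different sums, so two of them have the same sum. Cancel their common elements and isolate one remaining index $i$. This gives a switch for $i$ that avoids $F_i$, a contradiction. In particular, at most $n/(2m)$ indices are not robust.

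Put $J=4m^2$ and $h=\lfloor K/(16m^3)\rfloor$, so that $1/h\le32m^3/K$. Let

$$\Phi(y)=\Big|\frac1h\sum_{a=0}^{h-1}e^{2\pi\mathrm i ay}\Big|^2.$$

Then $0\le\Phi\le1$, and $\Phi(y)\le1/4$ when $\|y\|\ge1/h$.

Suppose that the conclusion fails. For each $\xi$ with $K/4<|\xi|\le H$, the average of $\Phi(\xi x_i)$ over robust $i$ is then at most $1-3/(8m)$. By averaging over $J$ independent choices of robust indices, we find values $b_1,\dots,b_J$ of robust points such that

$$\sum_{K/4<|\xi|\le H}\ \prod_{j=1}^J\Phi(\xi b_j)\le2^{m+1}e^{-3m/2}<1.\tag{3}$$

Greedily choose $2h$ switches for each $b_j$, all mutually disjoint. This is possible because together they use at most $4hJm\le K$ indices. For each $j$, take the first set from $h$ of its switches and the second set from the other $h$. The resulting sum is at most 1. Add indices outside all the switches until the sum $y_0$ lies in $[1-1/K,1]$. There are at least $4K$ such indices, which is enough.

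By exchanging the sides of switches, we see that $y_0+\sum_ja_jb_j$ is a subset sum for all integers $|a_j|\le h$. It lies within $(1+Jh)/K\le1/2$ of 1, so $\Psi$ is nonpositive there. Now let the $a_j$ be independent, each the difference of two independent uniform variables on $\{0,\dots,h-1\}$. Then

$$\mathrm E\,\Psi\Big(y_0+\sum_ja_jb_j\Big)=\sum_{|\xi|\le H}g_\xi\cos(2\pi\xi y_0)\prod_j\Phi(\xi b_j).$$

The term $\xi=0$ equals 1. The terms with $|\xi|\le K/4$ are nonnegative because $|1-y_0|\le1/K$. By (3), the expectation is positive, a contradiction. $\square$

In the next three lemmas we fix a safe $K$-family and a bound $U$ as in Theorem 3. We assume in addition that $K\ge\lambda^5$ and that, for some $\sigma\ge1/D$, all intervals $I_i=[\phi_i,s_i)$ satisfy

$$I_i\subseteq[1/(4K),1/K),\qquad\sigma\le s_i-\phi_i<2\sigma.\tag{4}$$

Say that item $i$ *meets* $M$ if $I_i$ contains a multiple of $1/M$, and let $f(M)$ be the number of items that meet $M$. For positive integers $k$ and $M$, the definition of $\psi_M$ gives

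$$\frac k{M+1}\le\phi_i\ \text{ and }\ s_i\le\frac kM\quad\Longrightarrow\quad M\text{ covers }i.\tag{5}$$

**Lemma 9.** *Let $m\in[m_0,\lambda]$ be an integer, and let $F$ be a set of at least $Km^3$ items. Assume one of the following:*

*(i) $m=\lambda$ and $H=6/(K\sigma)$;*

*(ii) all items of $F$ meet an integer $M\le\min\{D,2^m\}$, and $H=M/2$.*

*Then there is a set $\mathcal M$ of at most $m^4$ consecutive integers in $[1,1.2H]\subseteq[1,D]$ such that all but at most $|F|/m$ items of $F$ meet, or are covered by, an element of $\mathcal M$.*

*Proof.* We first choose points $x_i\in I_i$, for $i\in F$, and a function $\Psi$ to which Lemma 8 applies.

In case (ii), let $x_i$ be a multiple of $1/M$. Safety implies that no subset has $x$-sum 1. Take $g_\xi=1$, except that $g_{\pm M/2}=1/2$ when $M$ is even. Then $\Psi$ vanishes at every noninteger multiple of $1/M$, as required.

In case (i), let $N=\lceil3/\sigma\rceil\le3D$, and let $x_i$ be a multiple of $1/N$ in the closed middle third of $I_i$. If $|x(S)-1|\le1/2$, then $|S|\ge K/2$. Hence $\phi(S)\le x(S)-1/H$ and $s(S)\ge x(S)+1/H$, and safety forces $\|x(S)\|\ge1/H$. We use Selberg's function and its Fourier transform,

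$$g(y)=\frac{\sin^2\pi y}{\pi^2y^2(1-y^2)},\qquad\hat g(t)=\Big(1-|t|+\frac{\sin2\pi|t|}{2\pi}\Big)\mathbf 1_{|t|\le1}.$$

Here $0\le\hat g\le\hat g(0)=1$, and $g(y)\le0$ for $|y|\ge1$. With $g_\xi=\hat g(\xi/H)$, Poisson summation gives $\Psi(y)=H\sum_{j\in\mathbb Z}g(H(y+j))$. This is nonpositive when $\|y\|\ge1/H$.

In either case, let $\xi$ be given by Lemma 8, and let $\mathcal M$ consist of the integers within $129m^3$ of $\xi$. Since $m^5/4<\xi\le H$, this set has the stated size and range.

Consider an item with $|\xi x_i-k|\le32m^3/K$ for some integer $k$. As $\xi x_i>1/16$, we have $k\ge1$. Also $|k/x_i-\xi|\le128m^3$. Define $M'$ by $k/(M'+1)\le x_i<k/M'$. Then both $M'$ and $M'+1$ belong to $\mathcal M$. If $s_i>k/M'$, the item meets $M'$. If $\phi_i<k/(M'+1)$, it meets $M'+1$. Otherwise $M'$ covers it, by (5). $\square$

**Lemma 10.** *Let $m\ge2$ and $1\le M'<M\le\min\{2^m,1/(16K\sigma)\}$ be integers. There is a set of at most $6m^2$ integers in $[1,M]$ such that every item meeting both $M$ and $M'$ either meets $\gcd(M,M')$ or is covered by one of these integers.*

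*Proof.* Run the following form of Euclid's algorithm on $(M,M')$. Given a pair $a>b$, write down $2b,4b,\dots,2^jb$, where $2^jb<a\le2^{j+1}b$. Then write down $a-2^jb$ and replace $a$ by it. Each round preserves the greatest common divisor and at least halves the product of the pair. After at most $2m$ rounds, both entries equal $\gcd(M,M')$. At most $3m^2$ new numbers have been written. Each lies in $[1,M]$ and is a sum or difference of two earlier numbers, possibly equal.

Suppose item $i$ meets $M$ and $M'$ but not their greatest common divisor. Let $c$ be the first number written that it does not meet. Then $c=a\pm b$, where $k_a/a\in I_i$ and $k_b/b\in I_i$ for some integers $k_a,k_b$. Put $k=k_a\pm k_b$. For every $x\in[\phi_i,s_i]$,

$$|cx-k|<2\sigma(a+b)\le\frac1{4K}\le x.$$

Thus $(c-1)x<k<(c+1)x$ on $[\phi_i,s_i]$. In particular $k\ge1$, and hence $c\ge2$. Since $k/c\notin I_i$, either $s_i\le k/c$ or $\phi_i>k/c$. By (5), the item is covered by $c$ in the first case and by $c-1$ in the second. $\square$

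**Lemma 11.** *For every positive integer $M\le1/(16K\sigma)$, we have $f(M)\le U(\log M)^{18}$.*

*Proof.* Let $M$ be the least counterexample, and put $\mu=\log M$ and $m=\lceil\mu\rceil$. By (4), no item meets an integer that is at most $K$. So $K<M\le D$ and $m_0\le m\le\lambda$.

Apply Lemma 9(ii) to the $f(M)>U\mu^{18}$ items that meet $M$. Then apply Lemma 10 to each $M'\in\mathcal M$. The covering integers produced by these lemmas account for at most $m^4(1+6m^2)U\le f(M)/m$ items.

Let $\ell_1\ge\ell_2\ge\cdots$ be the numbers $\log\gcd(M,M')$ for $M'\in\mathcal M$, followed by zeros. Each of these greatest common divisors is a proper divisor of $M$, so $\ell_1\le\mu-1$. Minimality of $M$ gives

$$(1-2/m)f(M)\le\sum_{M'\in\mathcal M}f(\gcd(M,M'))\le U\sum_j\ell_j^{18}.$$

It therefore suffices to prove that

$$\sum_j\ell_j^{18}\le\mu^{18}-2\mu^{17}.\tag{6}$$

Two distinct elements of $\mathcal M$ have greatest common divisor at most $m^4$. A product of positive integers is at most their least common multiple times the product of their pairwise greatest common divisors, as one checks prime by prime. Hence

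$$\ell_1+\dots+\ell_j\le\mu+2j^2\log m.\tag{7}$$

For $j_0=\lceil m^{1/3}\rceil$, the right side is at most $1.1\mu$. So $\ell_2\le0.55\mu$, and $\ell_j\le1.1\mu m^{-1/3}$ for $j\ge j_0$. Since $|\mathcal M|\le m^4$, we obtain

$$\sum_{j\ge2}\ell_j^{18}\le1.1\mu\,\ell_2^{17}+O(\mu^{16}).$$

If $\ell_2\le\sqrt\mu$, this is $O(\mu^{16})$, while $\ell_1^{18}\le(\mu-1)^{18}\le\mu^{18}-3\mu^{17}$.

If $\ell_2>\sqrt\mu$, then (7) with $j=2$ gives $\ell_1\le\mu-\ell_2/2$. Also $1.1\mu\,\ell_2^{17}\le\mu^{17}\ell_2/4$. The whole sum is then at most $\mu^{18}-\mu^{17}\ell_2/4+O(\mu^{16})$.

In both cases (6) holds when $m_0$ is large enough. $\square$

**Proof of Theorem 3.** Suppose first that $K<\lambda^5$. For $K\le M<2K$, consider the items with $s_i\in(1/(M+1),1/M]$. By safety, at most $M$ of them have $\phi_i\le1/(M+1)$. The others are covered by $M$. So the family has at most $K(2K+U)\le3\lambda^5U$ items.

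Now let $K\ge\lambda^5$. Fewer than $2K$ items have $\phi_i<1/(4K)$, since any $2K$ of them would violate safety. The items with $s_i-\phi_i\le1/D$ are covered by $M=D$, so there are at most $U$ of them. The remaining items fall into at most $\lambda$ subfamilies satisfying (4), with $\sigma=2^j/D$. It suffices to show that each subfamily has at most $\lambda^{73}U$ items.

If Lemma 9 is applied with $m=\lambda$ and $|F|\ge\lambda^5U$, then some element of $\mathcal M$ is met by at least

$$\frac{(1-1/\lambda)|F|-\lambda^4U}{\lambda^4}\ge\frac{|F|}{\lambda^5}$$

items. Suppose a subfamily has more than $\lambda^{73}U$ items. Apply case (i) once and then case (ii) ten times, each time to the items just found. We obtain an integer $M$ with

$$M\le\frac{7.2\cdot0.6^{10}}{K\sigma}<\frac1{16K\sigma}\qquad\text{and}\qquad f(M)>\lambda^{18}U.$$

Since $\log M\le\lambda$, this contradicts Lemma 11. $\square$

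**Proof of Theorem 4.** The list has $O(D\lambda)$ tests, with rational weights of polynomial length. By Lemmas 1 and 2, only statement b) remains.

Split a feasible set into the items with $s_i>1$, the items with $s_i\le\min\{1,4/D\}$, and at most $\lambda$ dyadic size classes for the rest. Each part $A$ is feasible. It suffices to find a passing subset of each part with value $\Omega(\lambda^{-77})v(A)$.

*Sizes above 1.* Here each $q_i\le\delta$ and $1-\delta\le e^{-q(A)}$, so $q(A)\le2\delta$. Thus $A$ splits into at most five sets passing (T2).

*Sizes at most $\min\{1,4/D\}$.* The load has mean $\mu=\sum_{i\in A}q_is_i$ and variance at most $\mu$. If $\mu\ge4$, Chebyshev's inequality gives $\mathrm P(V_A)\ge5/9>\delta$. So $\mu<4$. Only $O(1)$ items have $56q_is_i>1$, and each of them passes (T1) alone. The others split into $O(1)$ sets passing (T3).

*Sizes in $(1/(2K),1/K]$ and above $4/D$.* Here $K<D/4$. Discard items of value zero, normalize $v(A)=1$, and put

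$$Q=K\lambda^{77},\qquad\pi_i=Qv_i.$$

Fewer than $384Q$ items have $\pi_i>1/384$. They split into at most $384\lambda^{77}$ sets of at most $K$ items, each passing (T1). We may therefore assume that the other items form a set $A'$ with $v(A')\ge1/2$.

For $i\in A'$, define

$$r_i=\min\{1,q_i/\pi_i\},\qquad\phi_i=\frac{\log(1/r_i)}{D-3}.$$

Form a random set $B\subseteq A'$ by including each $i$ independently with probability $\pi_i$. Then turn on each $i\in B$ independently with probability $r_i$. Since $\pi_ir_i\le q_i$, this experiment overflows with probability at most $\delta$. Given any unsafe $B$, it overflows with probability at least $2^{3-D}>4\delta$. Hence $B$ is safe with probability at least $3/4$.

Let $A_M$ be the set of items of $A'$ covered by $M$, and let $\beta=\max_{M\le D}v(A_M)$. By Chernoff's bounds,

$$\mathrm P(|B|<Q/4)\le e^{-Q/16},\qquad\mathrm P(|B\cap A_M|\ge6Q\beta+\lambda)\le2^{-\lambda}\le\frac1{6D}.$$

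So there is a safe $B$ for which none of these events occurs. Theorem 3 gives

$$Q/4\le\lambda^{75}(K+6Q\beta+\lambda).$$

As $\lambda^{75}(K+\lambda)\le Q/8$, it follows that $\beta\ge1/(48\lambda^{75})$.

Fix $M$ with $v(A_M)=\beta$, and let $i\in A_M$. Since $\psi_M(s_i)\ge s_i/2>2/D$, we have $\phi_i>0$, and so $r_i=q_i/\pi_i$. The covering inequality and $\psi_M(s_i)\le1$ give $D\psi_M(s_i)\le\log(1/r_i)+5$. Therefore

$$w_{K,M}(i)\le384\,\pi_i/K\le1,\qquad w_{K,M}(A_M)\le384\lambda^{77}\beta.$$

Next fit splits $A_M$ into at most $768\lambda^{77}\beta+1$ passing sets. One of them has value at least $1/(768\lambda^{77}+1/\beta)=\Omega(\lambda^{-77})$. $\square$

### A.2. Proofs for Section 6

**Proof of Proposition 5.** A set with $z(S)<T$ has fewer than $T$ elements, so $z(S)\le T-1/\Delta$. Thus $s(S)>1$ if and only if $z(S)\ge T$.

If some $S\subseteq A$ has $z(S)=T$, all its items are on with probability at least $2^{-\Theta T}>\delta$. Otherwise, every minimal overflowing subset of $A$ has at most $T$ elements and $z$-sum at least $T+1/\Delta$. Its items are all on with probability at most $2^{T-\Theta T-\Theta/\Delta}=2^{-n}\delta$. A union bound shows that $A$ is feasible. $\square$

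**Proof of Proposition 6.** Let $T=128t^2$. Assign to the vertices distinct primes $p_u>T$, the largest of which is $p\le(\nu t)^{O(1)}$. Put

$$N_u=(2t)!\prod_{u'\sim u}p_{u'}.$$

The set $Z_u$ contains $tT$ copies of each of the numbers

$$z=\frac1{p_u}+\frac j{N_u},\qquad N_u\le j<2N_u.$$

Its items have equal values summing to 1.

A sum of at most $T$ of all these numbers has denominator at most $\Delta=(2t)!\,p^{(r+1)T}$, so (1) defines an instance. The number of items, $\Delta$ and $\Theta$ are all at most $(\nu t)^{O(rt^2)}$. This gives the bounds on the running time and on $\delta$. By Proposition 5, it remains to study subsets with sum $T$.

*Statement 1.* Consider a nonempty set of at most $T$ items taken from an independent set of vertices. Suppose it contains $h\ge1$ items of $Z_u$. Its sum is $h/p_u$ plus a fraction whose denominator is prime to $p_u$. Since $h<p_u$, the sum is not an integer. Sets of more than $T$ items have sum greater than $T$.

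*Statement 2.* We use a standard argument that finds progressions in iterated sumsets (see Lev 1997). Suppose $A$ has value at least $2/t$ in $Z_u$, and write $N=N_u$. Let $J$ be the set of those $j$ of which $A\cap Z_u$ contains at least $T$ copies. Since $|A\cap Z_u|\ge2NT$, we have $|J|\ge N/t$. Put $a=\min J$ and $l=\max J-a$, so that

$$N>l\ge|J|-1\ge N/(2t).$$

The image $Y$ of $J-a$ in $\mathbb Z/l\mathbb Z$ contains 0 and has $|J|-1>l/(2t)$ elements. It therefore generates the subgroup of multiples of some divisor $d<2t$ of $l$.

Kneser's theorem states that the $k$-fold sumset $kY$, with stabilizer $\Gamma$, satisfies $|kY|\ge k|Y+\Gamma|-(k-1)|\Gamma|$. If $4tY$ were not the whole subgroup generated by $Y$, then $Y$ would meet at least two cosets of its stabilizer. This would give $|4tY|\ge2t|Y|>l$, which is impossible.

So every multiple of $d$ is congruent modulo $l$ to a sum of $4t$ elements of $J-a$, and that sum lies in $[0,4tl]$. Adding copies of $l$ and $0$, we see that for $h\ge8t$ every multiple of $d$ in $[4tl,(h-4t)l]$ is a sum of $h$ elements of $J-a$.

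Let $c=(a+l/2)/N\in[1,2)$, and let $h_u$ be the largest multiple of $d$ with $h_uc\le T/2$. Then $h_uc>T/2-4t$ and $30t^2\le h_u\le T/2$. The sums of $h_u$ elements of $J$ include every multiple of $d$ within distance $(h_u/2-4t)l\ge4tN$ of $h_ucN$. In particular, they include every multiple of $(2t)!$ in $[(T/2-1)N,\,TN/2]$.

Suppose now that $A$ also has value at least $2/t$ in $Z_{u'}$, where $u'\sim u$, and define $h_{u'}$ in the same way. The number $N_u(T/2-h_{u'}/p_{u'})$ is a multiple of $(2t)!$ in the interval above. Enough copies of each element of $J$ are available, so some $h_u$ distinct items of $A\cap Z_u$ have sum

$$\frac T2+\frac{h_u}{p_u}-\frac{h_{u'}}{p_{u'}}.$$

The same holds with $u$ and $u'$ exchanged. The two subsets together have sum $T$, so $A$ is infeasible. $\square$

**Proof of Theorem 7.** We use two published results.

- There is $\varepsilon_0>0$ for which it is NP-hard to distinguish 3-colorable 5-regular graphs (*yes* instances) from 5-regular graphs in which every 3-coloring leaves at least an $\varepsilon_0$ fraction of the edges monochromatic (*no* instances). See Feige et al. (2002), building on Petrank (1994).
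- For every $\eta>0$ there is $d_0$ such that a $d_0$-regular multigraph with the following property can be constructed in polynomial time on any vertex set. For any sets $B_1,\dots,B_k$ of density at most $\beta$, a random walk from a uniform vertex has its $j$th vertex in $B_j$ for all $j$ with probability at most $(\beta+\eta)^{k-1}$. See Hoory, Linial and Wigderson (2006).

Let $G_0$ be an instance of the first problem, with $\nu_0$ vertices. Let $G_1$ be its Cartesian product with a triangle, which is 7-regular. In the yes case, $G_1$ is 3-colorable. An independent set of $G_1$ is a proper partial 3-coloring of $G_0$. In the no case such a coloring omits at least $\varepsilon_0\nu_0/2$ vertices, so the independent set has density at most $\beta=(1-\varepsilon_0/2)/3$. Fix $\eta>0$ with $\gamma=\beta+\eta<1/3$.

We amplify the gap by a derandomized graph product, following Alon et al. (1995). The vertices of $G$ are the $\nu=3\nu_0d_0^{k-1}$ walks with $k$ vertices in the above multigraph on the vertex set of $G_1$. Two walks are adjacent if, at some position, their vertices are adjacent in $G_1$. The maximum degree of $G$ is $r\le7kd_0^{k-1}$.

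In the yes case, $G$ is $3^k$-colorable. In the no case, an independent set of $G$ uses an independent set of $G_1$ at each position, so it has at most $\gamma^{k-1}\nu$ vertices.

Apply Proposition 6 to $G$ with $t=\lceil\gamma^{-k}\rceil$. The total value is $\nu$. In the yes case, the items fit in $3^k$ feasible bins, one of which has value at least $3^{-k}\nu$. In the no case, every feasible set has value at most $(\gamma^{k-1}+2/t)\nu\le2\gamma^{k-1}\nu$, so at least $\gamma^{1-k}/2$ bins are needed. For both problems, the optima in the two cases differ by a factor of at least

$$\frac\gamma2\,(3\gamma)^{-k}.$$

For constant $k$ the reduction takes polynomial time, and this factor can be made arbitrarily large. This proves statement 1.

For $k=\lceil\log\log\nu_0\rceil$, both $r$ and $t$ are at most $(\log\nu_0)^{O(1)}$. The reduction then takes quasi-polynomial time and produces $\lambda\le(\log\nu_0)^{O(1)}$, while the gap is $(\log\nu_0)^{\Omega(1)}$. This proves statement 2 for a sufficiently small $c>0$. $\square$
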